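\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}\newcommand{\q}{\mathfrak q}
\newcommand{\rr}{\mathfrak r}\newcommand{\la}{\mathfrak a}
\newcommand{\C}{\mathbb C}\newcommand{\Fp}{\mathbb F_p}
\newcommand{\D}{\mathcal D}\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Frac}{Frac}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\inv}{inv}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\dv}{div}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{defn}{Definition}[section]
\newtheorem{theorem}{Theorem}
\title{Gaussian Elimination and the Gelfand--Kirillov Problem\\
for Finite $W$-Algebras}
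\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

We determine all finite $W$-algebras $U(\g,e)$ whose skew field of fractions is
a Weyl field. For simple $\g$ this happens precisely when $\g$ has type $A$, or
$e$ is regular, or $\g$ has type $B$ and $e$ is subregular. The proof rests on a
form of Gaussian elimination for Slodowy slices, which shows that the poles of a
Poisson map into a slice can be removed by conjugation.

\section{Introduction}
Let $\g$ be a complex semisimple Lie algebra with adjoint group $G$, Killing
form $\langle\,,\rangle$, Cartan subalgebra $\h$, Weyl group $W$ and adjoint
quotient $\chi:\g\to\h/W$. Complete a nilpotent element $e$ to an
$\mathfrak{sl}_2$-triple $(e,h,f)$, and let $\g_j$ be the $j$-eigenspace of
$\ad h$. Let $\m$ be the sum of $\g_{\ge2}$ and a subspace of $\g_1$ that is
Lagrangian for $\langle f,[\,,]\rangle$, and put $M=\exp\m$. The \emph{finite
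$W$-algebra} is
\[
U(\g,e)=\mathcal Q^M,\qquad
\mathcal Q=U(\g)\Big/\sum_{x\in\m}U(\g)(x-\langle f,x\rangle).
\]
It is a Noetherian domain, and we write $D(\g,e)$ for its skew field of
fractions. A \emph{Weyl field} is a $\C$-algebra isomorphic to
$\Frac(A_n\otimes\C[y_1,\dots,y_l])$ for some $n,l\ge0$, where $A_n$ is the
$n$th Weyl algebra.

The \emph{Slodowy slice} is $S=f+\g^e$, and $S_\lambda$ denotes its fibre over
$\chi(\lambda)$, for $\lambda\in\h$. For a nonzero scalar $b$ let $b^h\in G$ act
on $\g_j$ by $b^j$, and set
\[
b\star X=b^2\Ad(b^h)X\qquad(X\in S).
\]
We fix coordinates $\varphi_i$ on $S$ dual to a homogeneous basis of $\g^e$, so
that $\varphi_i(b\star X)=b^{j_i+2}\varphi_i(X)$ with $j_i\ge0$. We call
$1+j_i/2$ the degree of $\varphi_i$. The Lie--Poisson bivector
$P(X)\in\Lambda^2\g$ is given by $P(X)(x,y)=\langle X,[x,y]\rangle$. We use the
following facts from \cite{GG,Pr1,Sl}. They hold over any field of
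characteristic zero.
\begin{enumerate}
\item[(S1)] The action map $G\times S\to\g$ is smooth. A nilpotent element of $S$
other than $f$ has an orbit of larger dimension than that of $f$. The action map
$M\times S\to f+\m^\perp$ is an isomorphism.
\item[(S2)] Put $\rr=[e,\g]$. For every $X\in S$ the form $P(X)$ is
nondegenerate on $\rr$, so that $\g=\g^e\oplus[X,\rr]$. If $\pr_X$ is the
projection onto $\g^e$ and $(r_a)$ is a basis of $\rr$, then
\begin{equation}\label{split}
P(X)=P_S(X)+\sum c_{aa'}(X)\,[X,r_a]\wedge[X,r_{a'}],\qquad P_S(X)=\pr_XP(X),
\end{equation}
where the $c_{aa'}$ are polynomials. The bivector $P_S$ is the Poisson structure
given by Hamiltonian reduction by $M$. Its leaves are the components of the
intersections of $S$ with orbits, and $\pr_X[X,x]$ is the Hamiltonian vector
field of $\langle x,\cdot\rangle|_S$. We write $H_i$ for that of $\varphi_i$.
\item[(S3)] All fibres $S_\lambda$ are geometrically integral, of dimension
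$\dim S-\dim\h$. For the Kazhdan filtration, $\mathrm{gr}\,U(\g,e)$ is the
Poisson algebra of functions on $S$. The centre $Z(\g)$ of $U(\g)$ embeds in the
centre of $U(\g,e)$, and the quotient of $U(\g,e)$ by any character of $Z(\g)$
has the functions on $S_0$ as its graded algebra.
\end{enumerate}

Gelfand and Kirillov \cite{GK} conjectured that enveloping algebras of algebraic
Lie algebras have Weyl fields of fractions, and proved this for
$\mathfrak{sl}_n$. Futorny, Molev and Ovsienko \cite{FMO} took up the same
question for finite $W$-algebras and answered it positively for all nilpotent
elements of $\mathfrak{gl}_n$. Premet \cite{Pr2}, building on the irrationality
theorem of \cite{CKPR}, showed that $D(\g,0)$ is not a Weyl field if $\g$ is
simple and not of type $A$, $C$ or $G_2$. Petukhov \cite{Pe} deduced the same for
the minimal nilpotent orbit in those Lie algebras; see also the recent paper of
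Liu \cite{Liu}. In this article we answer the question for every pair $(\g,e)$
(Theorem~\ref{main}). Our concern is with $e\ne0$, but the argument does not
need this restriction. It uses neither \cite{CKPR} nor the main theorem of
\cite{Pr2}.

The method resembles the Gauss decomposition of Yangians, as used by Gow
\cite{Gow} and by Brundan and Kleshchev \cite{BK}. There a pivot is eliminated
from a matrix, what remains satisfies relations of the same kind, and an
induction leads to small rank. We treat an element of $\g$ with a pole in a similar
way. The pivot is its leading coefficient, what remains is a point of a Slodowy
slice, and Lemma~\ref{inherit} is the statement that the relations are inherited.
The use of $\mathfrak{sl}_2$-triples and of induction on orbits in such an
elimination goes back to the reduction theory of Babbitt and Varadarajan
\cite{BV}. Our obstruction is a quaternion class, as in Artin and Mumford
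\cite{AM}, but we need it to be unramified only along divisors where the Poisson
bracket is regular. The passage from skew fields to Poisson fields combines
reduction modulo $p$, as in \cite{Pr2,Ti}, with ideas of Tsuchimoto \cite{Ts} and
of Belov-Kanel and Kontsevich \cite{BKK}.

\section{Gaussian Elimination on Slodowy Slices}
In this section $\g$ is simple over an algebraically closed field $k$ of
characteristic zero. Let $\kappa$ be an extension of $k$ with algebraic closure
$\kappa^a$, and put
\[
\Omega=\bigcup_{m\ge1}\kappa^a((\pi^{1/m})),\qquad
\Omega_\kappa=\bigcup_{m\ge1}\kappa((\pi^{1/m})).
\]
Let $R\subset\Omega$ be the valuation ring and $R_+$ its maximal ideal. A bar
denotes reduction modulo $R_+$. Choose compatible primitive roots of unity
$\zeta_m$, and let $\tau$ be the automorphism
$\pi^{1/m}\mapsto\zeta_m\pi^{1/m}$ of $\Omega$. Its fixed field in
$\Omega_\kappa$ is $\kappa((\pi))$.

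Let $\D$ be the $R$-module of derivations of $\Omega$ generated by
$\theta=\pi\,d/d\pi$ and by the $k$-derivations of $\kappa^a$, acting on
coefficients. We have $\delta a\in aR$ for all $\delta\in\D$ and $a\in\Omega$.
For an $R$-submodule $L$ of a vector space over $\Omega$, we write $\Lambda^2L$
for the $R$-span of the products $x\wedge y$ with $x,y\in L$.

\begin{defn}
An element $Z\in\g(\Omega)$ is \emph{tame} if $P(Z)\in\Lambda^2L(Z)$, where
\[ L(Z)=\D Z+[Z,\g(R)]. \]
\end{defn}
Tameness is preserved by $G(R)$. Indeed, $P$ is equivariant, and for
$\gamma\in G(R)$ we have
$\delta(\Ad(\gamma)Z)=\Ad(\gamma)(\delta Z+[\gamma^{-1}\delta\gamma,Z])$ with
$\gamma^{-1}\delta\gamma\in\g(R)$.

\begin{lemma}\label{inherit}
Let $(e,h,f)$ be defined over $k$. Let $s\in S(\Omega)$ and $0\ne b\in R$ satisfy
$b\star s\in S(R)$. Then $\Ad(b^h)s$ is tame if and only if
\begin{equation}\label{slicetame}
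P_S(s)\in\Lambda^2\Big(\D s+\sum_iR\,b^{j_i}H_i(s)\Big).
\end{equation}
If this holds, then $\Ad(b'^{\,h})s$ is also tame for any $b'\in R$ with
$b\in b'R$ and $b'\star s\in S(R)$.
\end{lemma}
\begin{proof}
Put $y=b\star s$ and $Z=\Ad(b^h)s=b^{-2}y$. Since
$\delta Z=\Ad(b^h)\delta s+b^{-1}\delta b\,[h,Z]$, we have
$L(Z)=\Ad(b^h)\D s+[Z,\g(R)]$. As $y$ is an $R$-point of $S$, (S2) gives
$\g(R)=\g^e(R)\oplus[y,\rr(R)]$. Therefore
\[
L(Z)=L'\oplus[Z,\rr(R)],\qquad
L'=\Ad(b^h)\D s+\pr_y[Z,\g(R)]\subset\g^e(\Omega).
\]
By \eqref{split} and the linearity of $P$,
\[
P(Z)=\pr_yP(Z)+b^2\sum c_{aa'}(y)\,[Z,r_a]\wedge[Z,r_{a'}].
\]
The last sum lies in $\Lambda^2[Z,\rr(R)]$. So $Z$ is tame exactly when
$\pr_yP(Z)\in\Lambda^2L'$.

Now apply $\Ad(b^{-h})$. It carries $\pr_y$ to $\pr_s$, the bivector $\pr_yP(Z)$
to $P_S(s)$, and $\g(R)$ to $\bigoplus_jb^j\g_{-j}(R)$. By (S2), the module
$\pr_s[s,\g_{-j}(R)]$ is spanned by the $H_i(s)$ with $j_i=j$. This gives
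\eqref{slicetame}. The last assertion follows because all $j_i\ge0$.
\end{proof}

The next lemma deals with the situation in which the elimination stops.

\begin{lemma}\label{stop}
Let $(e,h,f)$ be a nonzero triple defined over $k$. Let $s\in S(R)$ have regular
reduction $\bar s$, and suppose that $\Ad(b^h)s$ is tame for some nonzero
$b\in R_+$. If $c\in G(\kappa^a)$ has finite order and fixes $e,h,f$ and
$\bar s$, then $c=1$.
\end{lemma}
\begin{proof}
All vector spaces in this proof are over $\kappa^a$. Let $\q=\g^e\cap\g_0$ be the
centralizer of the triple. Let $T\subset\g^e$ be the kernel of the differential
of $\chi|_S$ at $\bar s$. Since $\bar s$ is regular, $T$ is the image of
$P_S(\bar s)$. Reduce \eqref{slicetame} modulo $R_+$. The terms with $j_i>0$
vanish, as does $\theta s$, and the $H_i(\bar s)$ with $j_i=0$ span
$[\q,\bar s]$. Hence
\[
T\subset[\q,\bar s]+\mathrm{span}\{\delta\bar s\mid\delta\in\mathrm{Der}_k\kappa^a\}.
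\]
Differentiating $\Ad(c)\bar s=\bar s$ gives
$(\Ad c-1)\delta\bar s=-[\delta c\cdot c^{-1},\bar s]$, which lies in
$[\q,\bar s]$. Thus $(\Ad c-1)T\subset[\q,\bar s]$. Also $c$ acts trivially on
$\g^e/T$, because $\chi$ is invariant. Being semisimple, $c$ therefore acts
trivially on $\g^e/[\q,\bar s]$.

As a module over the group generated by $c$, the space $[\q,\bar s]$ is a
quotient of $\q$. So $\dim(\Ad c-1)\g^e\le\dim(\Ad c-1)\q$. Since
$\g^e=\q\oplus(\g^e\cap\g_{>0})$, the element $c$ fixes $\g^e\cap\g_{>0}$
pointwise. It then fixes the sum $\mathfrak v$ of all nontrivial irreducible
$\mathfrak{sl}_2$-submodules of $\g$. We have $\g=\q\oplus\mathfrak v$ and
$[\q,\mathfrak v]\subset\mathfrak v$, so the subalgebra generated by
$\mathfrak v$ is a nonzero ideal. It equals $\g$, and $c=1$ because $G$ is
adjoint.
\end{proof}

We call $g\in G(\Omega_\kappa)$ a \emph{gauge} if $c(g)=\tau(g)^{-1}g$ lies in
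$G(\kappa)$. Then $\tau^m(g)=g\,c(g)^{-m}$, so $c(g)$ has finite order.

\begin{proposition}\label{elim}
Let $X\in\g(\kappa((\pi)))$ satisfy $\chi(X)=\chi(\lambda)$ for a regular
$\lambda\in\h(\kappa^a)$. Suppose that, for some gauge $g$, the element
$Z=\Ad(g)^{-1}X$ is tame and does not lie in $\g(R)$. Then $X$ is conjugate under
$G(\kappa((\pi)))$ to an element of $\g(\kappa[[\pi]])$.
\end{proposition}
\begin{proof}
Put $c=c(g)$, so that $\tau Z=\Ad(c)Z$. Choose $b=\pi^r$, with $r>0$ rational,
such that $b^2Z$ lies in $\g(R)$ and has nonzero reduction $f\in\g(\kappa)$. This
is the pivot. It is nilpotent, since $\chi(Z)$ does not depend on $\pi$. If
$\tau b=\zeta b$, then $\Ad(c)f=\zeta^{-2}f$.

We can complete $f$ to a triple over $\kappa$ with $\Ad(c)h=h$ and
$\Ad(c)e=\zeta^2e$. To see this, take any triple containing $f$ and replace its
middle term by the $c$-invariant component $h$. Then $h\in[f,\g]$ and
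$[h,f]=-2f$. Morozov's lemma provides a unique $e$, and uniqueness gives
$\Ad(c)e=\zeta^2e$. In this proof $S$, $\rr$ and $\star$ refer to this triple. It
is conjugate under $G(\kappa^a)\subset G(R)$ to a triple over $k$. Hence the last
assertion of Lemma~\ref{inherit}, and Lemma~\ref{stop}, hold for it.

Since $\g=[\rr,f]\oplus\g^e$ and $\ad f$ is injective on $\rr$, the formal inverse
function theorem gives unique $x\in\rr\otimes R_+$ and $y\in f+\g^e\otimes R_+$,
both defined over $\Omega_\kappa$, with
\begin{equation}\label{gauss}
b^2Z=\exp(\ad x)\,y .
\end{equation}
Applying $\tau$ and using uniqueness, we find $\tau x=\Ad(c)x$. So $g\exp(x)$ is a
gauge with the same element $c$. Put $s=b^{-1}\star y$. The element
$\Ad(b^h)s=b^{-2}y$ is conjugate to $Z$ under $G(R)$, so it is tame.

Let $r'$ be the least non-negative rational number such that $b'=\pi^{r'}$
satisfies $b'\star s\in S(R)$. Then $r'<r$, because $\bar y=f$. Set
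\[
g'=g\exp(x)\,(b/b')^h,\qquad Z'=\Ad(g')^{-1}X=\Ad(b'^{\,h})s .
\]
As $c$ fixes $h$, the element $g'$ is a gauge and $c(g')$ fixes $h$. By
Lemma~\ref{inherit}, $Z'$ is tame.

Suppose that $r'>0$. Then $Z'\notin\g(R)$, and its pivot is the reduction of
$b'\star s$, a nilpotent element of $S$ other than $f$. By (S1) the orbit of the
pivot has grown in dimension. We repeat the construction with $g'$ in place of
$g$.

After finitely many steps we reach $r'=0$, so that $Z'=s\in S(R)$. Put
$c'=c(g')$. From $\tau s=\Ad(c')s$ we see that $c'$ fixes $\bar s$ and, by taking
components in $\g_{-2}$, that it fixes $f$. Since it fixes $h$ and $f$, it fixes
$e$. Moreover $\bar s$ is regular, as $\chi(\bar s)=\chi(\lambda)$. Now
Lemma~\ref{stop}, applied with the element $b$ of this last step, gives $c'=1$.
Thus $g'\in G(\kappa((\pi)))$ and $\Ad(g')^{-1}X=s$ has no pole.
\end{proof}

\section{Poles of Poisson Maps}
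We return to a semisimple $\g$ and a fixed slice $S$, both over $k$.

\begin{theorem}\label{poles}
Let $F\supset k$ be a field. Let $K=F(\xi_1,\dots,\xi_m)$ be a rational function
field with an $F$-linear Poisson bracket such that $\{\xi_i,\xi_j\}\in F[\xi]$.
Let $X\in S(K)$ define a Poisson homomorphism $k[S]\to K$, and suppose that
$\chi(X)=\chi(\lambda)$, where $\lambda$ is regular and algebraic over $F$. Let
$\pi\in F[\xi]$ be irreducible, and let $\kappa((\pi))$ be the completion of $K$
at $\pi$. Then $X$ is conjugate under $G(\kappa((\pi)))$ to an element of
$\g(\kappa[[\pi]])$.
\end{theorem}
\begin{proof}
We may assume that $\g$ is simple, that $X$ has a pole at $\pi$, and that
$\partial\pi/\partial\xi_1\ne0$. Take for $\kappa$ the algebraic closure of
$F(\xi_2,\dots,\xi_m)$ in the completion. In the coordinates
$\pi,\xi_2,\dots,\xi_m$ the bracket has regular coefficients, so it is given by a
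bivector
\[
\Pi=\pi^{-1}\theta\wedge V+\Pi_0,\qquad V\in\D,\quad\Pi_0\in\Lambda^2\D .
\]
By hypothesis, the map $\delta\mapsto\delta X$ sends $\Pi$ to $P_S(X)$.

Let $b=\pi^r$, where $r>0$ is least such that $b\star X\in S(R)$. For some $i$ the
function $z=\varphi_i(X)$ is then $b^{-j_i-2}$ times a unit. In particular
$u=\theta z/z$ is a unit of $R$. The derivation $H=z^{-1}\{z,\cdot\}$ is congruent
to $\pi^{-1}(uV-z^{-1}V(z)\,\theta)$ modulo $\D$. It follows that
\[
\Pi-u^{-1}\theta\wedge H\in\Lambda^2\D .
\]
Since $X$ is Poisson, $HX=z^{-1}H_i(X)\in R\,b^{j_i}H_i(X)$. Hence
\eqref{slicetame} holds for $s=X$, and $\Ad(b^h)X=b^{-2}(b\star X)$ is tame. It
does not lie in $\g(R)$, and $b^{-h}$ is a gauge. Proposition~\ref{elim} applies.
\end{proof}

To use this theorem we attach an invariant to conjugacy classes.

\begin{defn}
Let $w\in W$ have order two. A \emph{$w$-datum} consists of an algebraically
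closed field $k$ of characteristic zero, a field $F\supset k$, a quadratic
extension $F'=F(\sqrt d)$ with conjugation $\sigma$, and an element
$\lambda\in\h(F')$ such that $\sigma\lambda=w\lambda$ and the coordinates of
$\lambda$ are algebraically independent over $k$. A \emph{test field} is an
extension $E$ of $F$ in which $d$ is not a square.
\end{defn}
Given a $w$-datum, $S_\lambda$ is a smooth variety over $F$. Let $\alpha$ be a
root with $w\alpha=-\alpha$. Let $E$ be a test field, put $E'=E(\sqrt d)$, and let
$X\in\g(E)$ satisfy $\chi(X)=\chi(\lambda)$. Then $\alpha(\lambda)$ is a simple
eigenvalue of $\ad X$. If $v\in\g(E')$ is an eigenvector for it, then $\sigma v$
has eigenvalue $-\alpha(\lambda)$, so $\langle v,\sigma v\rangle\ne0$. We set
\[
\inv_\alpha(X)=\langle v,\sigma v\rangle\ \in\ E^\times/F^\times\Nm(E'^\times).
\]
This is independent of $v$ and is unchanged when $X$ is conjugated by $G(E)$.

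\begin{corollary}\label{obstruction}
Suppose that $F(S_\lambda)=F(\xi_1,\dots,\xi_m)$, where the $\xi_i$ are
algebraically independent and $\{\xi_i,\xi_j\}\in F[\xi]$. Then
$\inv_\alpha(X_0)=1$ for every test field $E$ and every $X_0\in S_\lambda(E)$.
\end{corollary}
\begin{proof}
Let $X$ be the generic point of $S_\lambda$, and let $\mathcal O$ be the local
ring of $S_\lambda$ at the image of $X_0$. Choose the eigenvector $v$ of $\ad X$
to be regular and nonzero at $X_0$. Then $a=\langle v,\sigma v\rangle$ is a unit
of $\mathcal O$.

Let $\pi\in F[\xi]$ be irreducible, with residue field $\kappa$. If $d$ is a square
in $\kappa$, then $\pi$ factors over $F'$, and so it is a constant times a norm.
Otherwise all norms have even order at $\pi$. By Theorem~\ref{poles}, $X$ is
conjugate to an element of $\g(\kappa[[\pi]])$, whose reduction still has
$\alpha(\lambda)$ as a simple eigenvalue. For a primitive eigenvector $v'$ of that
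element, $\langle v',\sigma v'\rangle$ is a unit. Hence $a$ has even order at
$\pi$.

Factoring $a$, we conclude that $a/a_0$ is a norm for some $a_0\in F^\times$. So
the quaternion algebra $(d,a/a_0)$ splits over $F(S_\lambda)$. The Brauer group of
a regular domain injects into that of its field of fractions \cite{AG}. The
algebra therefore splits over $\mathcal O$, and hence over $E$.
\end{proof}

\section{Slices of Small Rank}
Here $\g$ has type $B_2$, $C_3$, $D_4$ or $G_2$. In each case $-1\in W$, and we fix
a $(-1)$-datum.

\begin{lemma}\label{B2}
Let $\g=\mathfrak{sp}_4$, let $e$ be a long root vector, and let
$\alpha(\lambda)=\lambda_1+\lambda_2$. There is a point $X\in S_\lambda(F(t))$ with
$\inv_\alpha(X)\ne1$.
\end{lemma}
\begin{proof}
Write $\g=\mathfrak{sl}(V_1)\oplus\mathfrak{sl}(V_2)\oplus(V_1\otimes V_2)$, with
the triple spanning the first summand. Then
\[
X=\begin{pmatrix}0&\lambda_1^2\\1&0\end{pmatrix}\oplus
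\begin{pmatrix}0&\lambda_2^2/t\\t&0\end{pmatrix}
\]
lies in $S_\lambda(F(t))$, and we may take $v=(\lambda_1,1)\otimes(\lambda_2,t)$.
On $V_1\otimes V_2$ the Killing form is proportional to the product of the two
symplectic forms. So $\langle v,\sigma v\rangle$ is a constant multiple of
$\lambda_1\lambda_2t$. It has odd order at $t=0$, while constants and norms have
even order there.
\end{proof}

\begin{lemma}\label{subreg}
Let $\g$ have type $C_3$, $D_4$ or $G_2$, and let $e$ be subregular. Let
$\alpha,\beta$ be simple roots with $\alpha(\beta^\vee)=-1$. Then
$\inv_\alpha(X)\ne1$ for the generic point $X$ of $S_\lambda$.
\end{lemma}
\begin{proof}
The relevant degrees are as follows.
\[
\begin{array}{c|c|c}
&\text{coordinates on }S&\text{basic invariants}\\\hline
C_3&2,2,2,3,4&2,4,6\\
D_4&2,2,2,3,4,4&2,4,4,6\\
G_2&2,2,2,3&2,6
\end{array}
\]
At a subregular element $d\chi$ has corank one \cite[\S8.3]{Sl}. So the invariants
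of degree less than $6$ extend to a homogeneous coordinate system on $S$, by
functions $t_1,t_2,u$ of degrees $2,2,3$. The invariant of degree $6$ contains
$u^2$, since $S_0$ is integral. Each fibre of $\chi|_S$ is therefore a double cover
of the $(t_1,t_2)$-plane. As the degrees are integers, $b\star X$ depends only on
$a=b^2$, and we write it as $a\circ X$. The covering involution is
$\iota(X)=(-1)\circ X$. It acts as $-1$ on the Picard group of a fibre, because
every divisor $\Delta+\iota\Delta$ is pulled back from the plane.

Put $\lambda_0=\lambda/\sqrt d\in\h(F)$. Consider the variety $\widetilde S$ of
pairs $(Y,\mathfrak b)$, where $\mathfrak b$ is a Borel subalgebra,
$Y\in S\cap\mathfrak b$, and the image of $Y$ in
$\mathfrak b/[\mathfrak b,\mathfrak b]=\h$ is $a\lambda_0$ for some scalar $a$. By
the simultaneous resolution theorem \cite[\S\S5--6]{Sl}, $\widetilde S$ is smooth
over the $a$-line. Its fibre at $0$ is a resolution of $S_0$, and it contains a
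line $C$ of type $\beta$ in the flag variety, defined over $k$. The complement of
this fibre is $S_{\lambda_0}\times\mathbb G_m$. The fibre is an irreducible
principal divisor, so $\Pic\widetilde S_{F'}=\Pic(S_{\lambda_0})_{F'}$.
Restriction to $C$ thus gives a homomorphism
\[
\deg:\Pic(S_{\lambda_0})_{F'}\to\mathbb Z,
\]
which is Galois invariant since $\widetilde S$ and $C$ are defined over $F$. The
bundle $\mathcal L$ of eigenlines for $\alpha$ extends to $\widetilde S$ as the
line bundle on the flag variety attached to $\alpha$. Hence
$\deg\mathcal L=\pm\alpha(\beta^\vee)$ is odd.

The map $Y\mapsto\sqrt d\circ Y$ identifies $(S_{\lambda_0})_{F'}$ with
$(S_\lambda)_{F'}$, and matches the eigenline bundles. Under it, the conjugation
$\sigma$ of $(S_\lambda)_{F'}$ becomes the conjugation of $(S_{\lambda_0})_{F'}$
followed by $\iota$. So $\deg\sigma\Delta=-\deg\Delta$ for divisors $\Delta$ on
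$(S_\lambda)_{F'}$.

Suppose that $\inv_\alpha(X)=1$. Then $\mathcal L$ has a rational section $v$ for
which $\langle v,\sigma v\rangle$ is a nonzero constant. The pairing between
$\mathcal L$ and $\sigma\mathcal L$ is perfect, so $\dv v+\sigma\dv v=0$. As
$\sigma$ permutes the prime divisors, $\dv v=\Delta-\sigma\Delta$ for some
$\Delta$. This makes $\deg\mathcal L=2\deg\Delta$ even, a contradiction.
\end{proof}

\section{Maps Between Slices}
We now move these examples into larger Lie algebras. We use induction of nilpotent
orbits from Levi subalgebras, which preserves codimension in the nilpotent cone
\cite[Ch.~7]{CM}.

\begin{lemma}\label{move}
Let $\mathfrak z\oplus\la$ be a Levi subalgebra of $\g$, with centre $\mathfrak z$
and derived algebra $\la$. Let $S'$ be the slice of a triple $(e',h',f')$ in $\la$,
and suppose that $e$ lies in the closure of the orbit induced from $e'$. Let
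$E\supset k$ be a field, and let $z\in\mathfrak z(E)$ and $Y\in S'(E)$ be such that
$z+Y$ is regular semisimple in $\g$. Then $z+Y$ is conjugate under
$G(E((\varepsilon)))$ to a point of $S$.
\end{lemma}
\begin{proof}
Let $\mathfrak u$ be the nilradical of a parabolic subalgebra with the given Levi
factor. Choose $u\in\mathfrak u(k)$ with $f'+u$ in the induced orbit. The element
\[
Z=\varepsilon^2\big(z+\Ad(\varepsilon^{h'})Y\big)+u
\]
lies in $\g(E[[\varepsilon]])$ and reduces to $f'+u$. Its first summand acts
invertibly on $\mathfrak u$, so $u$ can be removed by conjugating with an element
of $\exp\mathfrak u(E((\varepsilon)))$. Thus $\varepsilon^{-2}Z$ is conjugate to
$z+Y$.

The image of $G\times S\to\g$ is open and $G$-stable, and it contains $e$. So it
contains $f'+u$. By smoothness and Hensel's lemma, $Z$ is conjugate to some
$Z'\in S(E[[\varepsilon]])$. The point $\varepsilon^{-1}\star Z'$ has the required
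property.
\end{proof}

We call $(\g,e)$ \emph{admissible} if each simple ideal of $\g$ satisfies one of
the following: it has type $A$; the component of $e$ in it is regular; it has type
$B_l$ with $l\ge2$ and the component of $e$ in it is subregular. Here $C_2$ counts
as $B_2$.

\begin{proposition}\label{bad}
If $(\g,e)$ is not admissible, there are an element $w\in W$ of order two and a
root $\alpha=-w\alpha$ with the following property. For every $w$-datum, there are
a test field $E$ and a point $X\in S_\lambda(E)$ with $\inv_\alpha(X)\ne1$.
\end{proposition}
\begin{proof}
Take a simple ideal that violates the definition. Choose a subdiagram of its Dynkin
diagram, with corresponding subalgebra $\la$, and an element $e'\in\la$, as follows.
\[
\begin{array}{c|cccc}
\text{ideal}&B_l\ (l\ge2)&C_l\ (l\ge3),\ F_4&D_l\ (l\ge4),\ E_6,E_7,E_8&G_2\\\hline
\la&B_2&C_3&D_4&G_2\\
e'&\text{minimal}&\text{subregular}&\text{subregular}&\text{subregular}
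\end{array}
\]
We induce $e'$ from the Levi subalgebra $\la+\h$. In the other simple ideals the
induced orbit is regular. In the chosen ideal it is subregular in the last three
cases, so its closure contains all non-regular nilpotent elements. In type $B_2$ it
is the minimal orbit, whose closure omits only the regular and subregular orbits.
In type $B_l$ with $l\ge3$ it has Jordan type $(2l-3,3,1)$. An orthogonal partition
of $2l+1$ other than $(2l+1)$ and $(2l-1,1,1)$ has at least three parts, all at most
$2l-3$, so it is dominated by $(2l-3,3,1)$. In every case, then, $e$ lies in the
closure of the induced orbit.

Let $w$ be the longest element of the Weyl group of $\la$. For a $w$-datum write
$\lambda=z+\lambda'$, with $z\in\mathfrak z$ and $\lambda'\in\h\cap\la$. Then
$\sigma z=z$ and $\sigma\lambda'=-\lambda'$. Lemma~\ref{B2} or Lemma~\ref{subreg}
gives a root $\alpha$ of $\la$, a test field $E_0$ and a point
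$Y\in S'_{\lambda'}(E_0)$ with $\inv_\alpha(z+Y)=\inv_\alpha(Y)\ne1$. An element of
$E_0^\times$ that becomes a norm over $E_0((\varepsilon))$ is already a norm, as we
see from leading coefficients. So Lemma~\ref{move} gives the required point, with
$E=E_0((\varepsilon))$.
\end{proof}

\section{Gauss Decomposition and Reduction Modulo $p$}
We take the triple and $\m$ to be defined over $\mathbb Q$, with $h\in\h$ dominant.
The Gauss decomposition $N_+TN_-$ of the simply connected group identifies
$N_+\times T$ with an open subset of its quotient by $N_-$. An element $x\in\g$ acts
there by a vector field
\begin{equation}\label{field}
\sum_iu_{x,i}(y)\,\partial_i+\sum_jv_{x,j}(y)\,\mu_j,\qquad
\mu_j=t_j\,\partial/\partial t_j,
\end{equation}
where $y_i$ and $t_j$ are coordinates on $N_+$ and $T$. This gives a homomorphism
$U(\g)\to\mathrm{Diff}(N_+)\otimes\C[\mu]$. On $Z(\g)$ it is the Harish-Chandra
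isomorphism onto the invariants of $W$, for the action shifted by the half-sum of
the positive roots.

Write $N_+\cong M\times\mathbb A^n$ as an $M$-variety, where $2n=\dim S_\lambda$.
The Hamiltonian reduction of $\mathrm{Diff}(N_+)$ by $M$ is then $A_n$, and we
obtain a homomorphism
\[
\Phi:U(\g,e)\to\A=A_n\otimes\C[\mu].
\]
If we read \eqref{field} in commuting variables, we obtain the
Grothendieck--Springer map $T^*N_+\times\h\to\g$ over the big cell. Its reduction by
$M$ is a Poisson map $\Phi_0:T^*\mathbb A^n\times\h\to S$. For regular $\lambda$,
the first map embeds $T^*N_+$ as an open subset of the orbit of $\lambda$. So
$\Phi_0(\cdot,\lambda)$ is an open embedding into $S_\lambda$, with dense image by
(S3).

Fix generators $\Theta_i$ of $U(\g,e)$ over $\mathbb Q$ with symbols $\varphi_i$.
These generators, the maps above, the rational inverse of $\Phi_0(\cdot,\lambda)$
and the isomorphism in (S1) can all be reduced modulo a large prime $p$. Let $U_p$
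be the algebra of invariants of the algebraic group $M$ in $\mathcal Q_{\Fp}$. By
(S1) we have $\mathrm{gr}\,U_p\subset\Fp[S]$. So equality holds, and the $\Theta_i$
generate $U_p$. Let $\eta=(\eta_1,\dots,\eta_{2n})$ be the $p$th powers of the
generators of $A_n$. The next lemma describes the $p$-centre of $U_p$; compare
\cite{GT,Pr1}.

\begin{lemma}\label{pcentre}
For large $p$ there is a point $X$ of $S$, with coordinates in the centre of $U_p$,
such that $\Phi(X)=\Phi_0(\eta,\lambda)$, where $\lambda_j=\mu_j^p-\mu_j$. The
homomorphism $\Phi$ is injective, both modulo large $p$ and over $\C$.
\end{lemma}
\begin{proof}
The rule $x\mapsto x^p-x^{[p]}$ gives an equivariant homomorphism from the
Frobenius twist of the symmetric algebra of $\g_{\Fp}$ to the centre of
$U(\g_{\Fp})$. The ideal of $f+\m^\perp$ is sent to zero in $\mathcal Q_{\Fp}$.
Regard $\varphi_i$ as an $M$-invariant function on $f+\m^\perp$. Its image $X_i$ is a
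central element of $U_p$ with symbol $\varphi_i^p$. For vector fields the map
$\partial\mapsto\partial^p-\partial^{[p]}$ is $p$-linear \cite[\S1.3]{BMR}. Hence
$x^p-x^{[p]}$ acts as \eqref{field} with $y_i,\partial_i,\mu_j$ replaced by
$y_i^p,\partial_i^p,\lambda_j$. Reduction by $M$ gives the formula for $\Phi(X)$.

Since $\Phi_0$ is dominant, $\Phi$ is injective on $\Fp[X]$. The domain $U_p$ is
finite over this central subalgebra, so every nonzero ideal meets it nontrivially.
Thus $\Phi$ is injective modulo all large $p$, and therefore over $\mathbb Q$
and~$\C$.
\end{proof}

\begin{lemma}\label{centre}
The centre of $D(\g,e)$ is $F_0=\Frac Z(\g)$.
\end{lemma}
\begin{proof}
By (S3), the algebra $U(\g,e)\otimes_{Z(\g)}F_0$ has a filtration with graded
algebra $F_0[S_0]$, and this filtration extends to $D(\g,e)$. The symbol of a nonzero
central element $z$ is a Poisson central element of $F_0(S_0)$. Since $S_0$ is
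geometrically integral and has an open leaf, the symbol is a constant $a\in F_0$. So
every nonzero central element has degree zero. Applied to $z-a$, this gives $z=a$.
\end{proof}

\begin{proposition}\label{transfer}
Suppose that $D(\g,e)$ is a Weyl field, and let $w\in W$ have order two. There is a
$w$-datum for which $F(S_\lambda)=F(\xi_1,\dots,\xi_{2n})$, where the $\xi_i$ are
algebraically independent and have constant Poisson brackets.
\end{proposition}
\begin{proof}
We first find such generators in characteristic $p$. We then bound their degrees
independently of $p$ and return to characteristic zero.

By Lemma~\ref{centre}, $D(\g,e)$ is the skew field of fractions of a subalgebra
$A_{n'}\otimes Z(\g)$. Let $q_1,\dots,q_{2n'}$ be the standard generators of
$A_{n'}$. Write $\Theta_i=c_id_i^{-1}$, where $c_i$ and $d_i$ are polynomials in the
$q_j$ and in generators of $Z(\g)$ defined over $\mathbb Q$. Using $\Phi$, regard
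$D(\g,e)$ as a subring of $\Frac\A$, and write each $q_j$ and each $d_i$ as a fraction
of elements of $\A$. Finitely many nonzero complex coefficients occur in all these
expressions. By Cassels' theorem \cite{Ca}, for infinitely many $p$ the field they
generate embeds in $\mathbb Q_p$ in such a way that all of them become units.

Take such a prime, sufficiently large, and work over this field of coefficients. The
$p$-adic valuation extends to $\A$, by taking the minimum over coefficients, and then
to $\Frac\A$. The residue skew field is $\mathcal E=\Frac A_n(L')$, where
$L'=\Fp(\mu)$. It has dimension $p^{2n}$ over its centre
\[ K'=L'(\eta)=L'(X). \]
The $q_j$ and $d_i$ have nonzero residues, which we denote by the same letters. Put
$\xi_j=q_j^p$ and $L=L'^{\,W}$. The integral shift in the action of $W$ on $\mu$ does
not affect $\lambda=\mu^p-\mu$, so $W$ acts linearly on $\lambda$.

In characteristic $p$ the Weyl algebra is Azumaya. Hence $L(\xi)$ and the $q_j$
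generate a central division algebra of dimension $p^{2n'}$ over $L(\xi)$. It contains
the $\Theta_i$, and so the coordinates of $X$. These are central, so
$L(X)\subset L(\xi)$, and transcendence degrees give $n\le n'$. Likewise $K'(\xi)$ and
the $q_j$ generate a subalgebra of $\mathcal E$ of dimension $p^{2n'}[K'(\xi):K']$ over
$K'$. It follows that $n'=n$ and that all $\xi_j$ lie in $K'$. Thus $K'=L'(\xi)$, and
the $\xi_j$ are algebraically independent over $L'$. Since
$[K':L(\xi)]=[L':L]\ge[K':L(X)]$, we obtain
\begin{equation}\label{equal}
L(\xi)=L(X)=L(S_\lambda).
\end{equation}

For $a,a'\in K'$ with lifts $\tilde a,\tilde a'$, the residue of
$-p^{-1}[\tilde a,\tilde a']$ is independent of the lifts. It defines an $L'$-linear
biderivation. If $[q,q']=1$, then $[q^p,q'^p]\equiv p!\equiv-p$ modulo $p^2$. So both
$\eta$ and $\xi$ satisfy the canonical relations for this biderivation. Since $\Phi_0$
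is Poisson, the biderivation is the bracket of $S_\lambda$, and
$\{\xi_i,\xi_j\}=[q_i,q_j]\in\{0,\pm1\}$.

Next we bound degrees. For $a\in\mathcal E$ let $\det a\in K'$ be the determinant of
left multiplication by $a$. Use the basis of monomials $m_s$ in the generators of $A_n$
with all exponents less than $p$. If $a\in A_n(L')$ has degree at most $B$, the
coefficient of $m_s$ in $am_t$ has degree at most $(B+\deg m_t-\deg m_s)/p$ in $\eta$.
So $\det a$ has degree at most $p^{2n-1}B$. We have $q_j=a_jb_j^{-1}$, where the degrees
of $a_j$ and $b_j$ are at most some $B$ independent of $p$. Then
\[
\xi_j^{\,p^{2n}}=\det\xi_j=(\det a_j/\det b_j)^p .
\]
Hence the numerator and denominator of $\xi_j$, in lowest terms, have degree at most $B$
in $\eta$.

Extend scalars to $F'_{(p)}=\overline{\mathbb F}_p(\mu)$, and let $F_{(p)}$ be the fixed
field of $w$. The $\eta_i$ are fixed rational functions of $X$ and $\lambda$. So
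$\xi_j=P_j(X)/Q(X)$, where $P_j$ and $Q$ are polynomials over $F'_{(p)}$ whose degrees
are bounded independently of $p$. By \eqref{equal} we may take their coefficients in
$F_{(p)}$: multiply above and below by the conjugate of $Q$, and average the numerator
with its conjugate. Again by \eqref{equal}, over an algebraic closure of $F'_{(p)}(X)$
the point $X$ is the only solution of
\begin{equation}\label{unique}
Y\in S_\lambda,\qquad Q(Y)\ne0,\qquad P_j(Y)=\xi_jQ(Y)\quad(1\le j\le2n).
\end{equation}
Indeed, any solution is a generic point of $S_\lambda$, and on generic points the map
$\xi$ has an inverse.

Finally, take ultraproducts with respect to a non-principal ultrafilter on our set of
primes. The fields $\overline{\mathbb F}_p\subset F_{(p)}\subset F'_{(p)}$ and the points
$\lambda$ give a $w$-datum $(k,F,F',\lambda)$. Because their degrees are bounded, the
$P_j$ and $Q$ give polynomials over $F$. By \L o\'s's theorem the $\xi_j$ are
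algebraically independent over $F$, so $X$ is a generic point of $S_\lambda$. By the same
theorem the brackets $\{\xi_i,\xi_j\}$ are constant, and $X$ is the only solution of
\eqref{unique} in an algebraically closed field. Thus $X$ has no other conjugate over
$F(\xi)$. The characteristic is now zero, so $F(X)=F(\xi)$.
\end{proof}

\section{The Skew Field of $U(\g,e)$}
It remains to treat the admissible pairs.

\begin{lemma}\label{good}
If $(\g,e)$ is admissible, then $D(\g,e)$ is a Weyl field.
\end{lemma}
\begin{proof}
Direct sums of Lie algebras give tensor products of $W$-algebras, so we may assume that
$\g$ is simple. The field $F_0$ is rational and the Weyl algebras over it are simple. It
therefore suffices to find elements that satisfy the Weyl relations and generate
$D=D(\g,e)$ as a skew field over $F_0$. If $e$ is regular, then $D=F_0$ by Kostant's
theorem.

In type $A$, the theorem of \cite{FMO} concerns $\mathfrak{gl}_{l+1}$. It says that
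$D(z)$ is a Weyl field, where $z$ is a central variable. Its centre is $F_0(z)$. Let $q_j$
be Weyl generators, and write $\Theta_i=c_id_i^{-1}$, where $c_i,d_i$ are polynomials in
the $q_j$ over $F_0[z]$. For all but finitely many $a\in\C$, the $q_j$ and $d_i$ are units
for the $(z-a)$-adic valuation. The values of the $q_j$ at $z=a$ are then the elements we
need.

Now let $\g=\mathfrak{so}_{2l+1}$ and let $e$ have Jordan type $(2l-1,1,1)$. Then
$\q=\mathfrak{so}_2$. The coordinates on $S$ are $x^\pm$, of degree $l$ and $\q$-weight
$\pm1$, together with coordinates of weight zero and degrees $1,2,4,\dots,2l-2$. Let $t$ be
the one of degree $1$, and write
\[
\det(u-X)=u^{2l+1}+I_1u^{2l-1}+\dots+I_lu .
\]
Where $x^\pm=0$, this is $u^2-t^2$ times the characteristic polynomial on the regular
slice of $\mathfrak{so}_{2l-1}$. By degree and weight, it follows that
$t,x^\pm,I_1,\dots,I_{l-1}$ are coordinates on $S$, and that $I_l-a\,x^+x^-$ is a
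polynomial in $t,I_1,\dots,I_{l-1}$ for some constant $a$. Here $a\ne0$, since $S_0$ is
reduced.

Lift the $I_j$ to $Z(\g)$, lift $t$ to the image $\Theta^0$ of a generator of $\q$, and
lift $x^\pm$ to weight vectors $\Theta^\pm$. After scaling $\Theta^0$ we have
$[\Theta^0,\Theta^\pm]=\pm\Theta^\pm$. Every element of weight zero and degree less than
$2l$ lies in $Z(\g)[\Theta^0]$. The relation for $I_l$ then shows that
$\Theta^+\Theta^-\in Z(\g)[\Theta^0]$. So $D$ is generated over $F_0$ by
$(\Theta^+)^{-1}\Theta^0$ and $\Theta^+$, whose commutator is $1$.
\end{proof}

\begin{theorem}\label{main}
Let $e$ be a nilpotent element of a complex semisimple Lie algebra $\g$. The skew field of
fractions of $U(\g,e)$ is a Weyl field if and only if $(\g,e)$ is admissible. For simple
$\g$, this means that one of the following holds:
\begin{enumerate}
\item $\g$ has type $A$;
\item $e$ is regular;
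\item $\g\cong\mathfrak{so}_{2l+1}$ with $l\ge2$, and $e$ is subregular.
\end{enumerate}
\end{theorem}
\begin{proof}
Lemma~\ref{good} gives one direction. Suppose that $(\g,e)$ is not admissible, and take $w$
and $\alpha$ from Proposition~\ref{bad}. If $D(\g,e)$ were a Weyl field, then
Proposition~\ref{transfer} and Corollary~\ref{obstruction} would give a $w$-datum for which
$\inv_\alpha$ is trivial at all points of $S_\lambda$ over all test fields. This
contradicts Proposition~\ref{bad}.
\end{proof}

\begin{corollary}
Suppose that $(\g,e)$ is not admissible.
\begin{enumerate}
\item The skew field $\Frac(U(\g,e)\otimes A_m\otimes\C[y_1,\dots,y_l])$ is not a Weyl
field for any $m,l\ge0$.
\item The Poisson field $\C(S)$ is not a rational function field in Darboux coordinates and
Poisson central variables.
\end{enumerate}
\end{corollary}
\begin{proof}
For the first part we may assume that $l\ge m$. The skew field is then
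$D(\g\oplus\mathfrak{sl}_2^{\,l},e+e')$, where $e'$ is zero in $m$ summands and regular in
the others. This pair is not admissible.

For the second part, the Poisson centre of $\C(S)$ is $\C(\h)^W$, so the central variables
would generate this field. Take $w$ from Proposition~\ref{bad}, and the $w$-datum with
$F'=\C(\h)$, $F=\C(\h)^w$ and $\lambda$ the generic point of $\h$. The Darboux coordinates
would generate $F(S_\lambda)$ over $F$, contrary to Corollary~\ref{obstruction}.
\end{proof}

\end{document}
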